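\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\tm}{\mathsf t}
\newcommand{\Hg}{\mathcal H}
\newcommand{\Eg}{\mathcal E}
\newcommand{\Dg}{\mathcal D}
\newcommand{\Xg}{\mathcal X}
\newcommand{\Yg}{\mathcal Y}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ad}{\operatorname{ad}}
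\newcommand{\tri}{|\!|\!|}

\title{$L^p$-boundedness of wave operators for three-body
Schr\"odinger operators with threshold resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study the wave operators $W_\pm$ of three particles in $\R^3$ with
smooth, compactly supported pair potentials. No pair has a bound state,
but any number of pairs may have a zero energy resonance, so systems
with the Efimov effect are included. If zero is a regular point of the
three-body operator, we prove that $W_\pm\chi(H_0)$ are bounded in
$L^p(\R^6)$ for $3/2<p<3$ and all $\chi\in C_0^\infty(\R)$. If one
pair is resonant and a second pair interacts, we prove that they are
unbounded for every other $p$. Thus a third particle reduces the range
$1<p<3$ of a two-body resonance to exactly $3/2<p<3$, and the
infinitely many Efimov states cause no further loss.
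\end{abstract}

\section{Introduction}

Let $X\cong\R^6$ be the configuration space of three particles in
$\R^3$ of arbitrary masses, with the centre of mass removed and the
metric chosen so that the kinetic energy is $H_0=-\Delta$. A pair
$a=(ij)$ determines the plane $X_a=\{x_i=x_j\}$ and its orthogonal
complement $X^a$. Both have dimension three, and we write $x=x^a+x_a$.
We consider
\[
H=H_0+\sum_aV_a(x^a).
\]
\begin{assumption}\label{ass}
Each $V_a\in C_0^\infty(X^a)$ is real, and $H^a=-\Delta+V_a\ge0$ in
$L^2(X^a)$.
\end{assumption}
The pair $a$ is {\it resonant} if $H^a\ph=0$ has a nontrivial solution
which tends to zero at infinity. The following facts are known.
\begin{enumerate}
\item[(i)] The essential spectrum of $H$ is $[0,\infty)$. There are no
positive eigenvalues and no singular continuous spectrum, and
$\la x\ra^{-1}(H-E-i\ep)^{-1}\la x\ra^{-1}$ is bounded uniformly for
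$\ep>0$ and $E$ in compact subsets of $(0,\infty)$ (\cite{FH,PSS}).
\item[(ii)] The strong limits
$W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$ exist and their range is
the absolutely continuous subspace of $H$ (\cite{SS}). Hence, for Borel
functions $F$,
\begin{equation}\label{inter}
F(H)P_{ac}(H)=W_\pm F(H_0)W_\pm^*.
\end{equation}
\end{enumerate}
With two or three resonant pairs, infinitely many negative eigenvalues
accumulate at zero. This is the Efimov effect (\cite{Ef,Yaf,So}).

By \eqref{inter}, $L^p$ bounds for $W_\pm$ carry estimates for the
free operator over to $H$. For two particles it is well understood when
such bounds hold. In $\R^3$ they hold for $1\le p\le\infty$ if there is
no threshold singularity (\cite{Y95}; see \cite{BS} for weaker
hypotheses). Yajima \cite{Y16} proved that they hold for $1<p<3$
whatever the singularity is, and fail for $p\ge3$ if there is a
resonance. Higher dimensions are treated in \cite{GG,Y16}, and the
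remaining low energy endpoint cases in \cite{CMY}. The range $1<p<3$
also holds for a particle with finitely many point interactions
(\cite{DMSY}).

For three or more particles, the closest earlier results concern weak
coupling (Kato smoothing in \cite{IO}, Strichartz estimates in
\cite{Ho}) or the singularities of the scattering matrix at a fixed
positive energy (\cite{Ha,Va}). We know of no published $L^p$ bound for
three-body wave operators. In this paper we solve the threshold problem
of \cite{Y16} for three particles with resonant pairs. A resonance is
then no longer a perturbation of finite rank at one energy. It is
present at every total energy, and the resolvent has infinitely many
poles near zero.

\begin{definition}
Zero is {\rm regular} for $H$ if $\psi=0$ is the only solution of
$H\psi=0$ such that $\la x\ra^{\ep-1}\psi\in L^2(X)$ for some $\ep>0$.
\end{definition}

\begin{theorem}\label{main}
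Suppose Assumption \ref{ass}, and let $\chi\in C_0^\infty(\R)$.
\begin{enumerate}
\item[{\rm(1)}] If zero is regular for $H$, then $W_\pm\chi(H_0)$ are
bounded in $L^p(X)$ for $3/2<p<3$.
\item[{\rm(2)}] Suppose that $a$ is resonant, that $V_b\ne0$ for some
$b\ne a$, and that $\chi\not\equiv0$ on $(0,\infty)$. Then
$W_\pm\chi(H_0)$ are unbounded in $L^p(X)$ for $1\le p\le3/2$ and for
$3\le p\le\infty$. Hence so are $W_\pm$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Under the hypotheses of {\rm(1)}, for $2\le p<3$,
\[
\|e^{-itH}\chi(H)P_{ac}(H)\|_{L^{p'}\to L^p}\le C|t|^{-6(1/2-1/p)}.
\]
The orthogonal projection onto the closed span of all bound states is
bounded in $L^p(X)$ for $3/2<p<3$.
\end{corollary}
The estimate follows from \eqref{inter}. The projection equals
$\chi(H)-\chi(H)P_{ac}(H)$ if $\chi=1$ on $[\inf\sigma(H),0]$, and
$\chi(H)$ is bounded in $L^p$ by \cite{JN}.

\begin{remark}
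(1) If only the resonant pair interacts, $W_\pm$ are tensor products
and the range is $1<p<3$ by \cite{Y16}. The failure for $1<p\le3/2$ is
a three-body effect.

\noindent(2) Regularity is the analogue of generic type and is
compatible with the Efimov effect; see Lemma \ref{generic}.

\noindent(3) The energy cut-off in statement (1) is arbitrary, but we
do not remove it. Nor do we treat pairs with bound states or, in
statement (1), a non-regular three-body threshold.
\end{remark}

Complex conjugation exchanges $W_+$ and $W_-$, so we consider only
$W=W_-$. We write $\hat u$ for a Fourier transform, $A^T$ for the
transpose with respect to the bilinear pairing $\la\cdot,\cdot\ra$, and
$\tau\wedge\tau'=\min(\tau,\tau')$. We fix $\lam_1\ge1$ such that
$\chi(\lam^2)=0$ for $\lam\ge\lam_1$. Constants in $\les$ may depend on
$\lam_1$ and the potentials.

Section 2 sets up Faddeev's equations \cite{Fa}. In Section 3 we solve
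them uniformly as the energy tends to zero. This uses the Mellin
transform, as in \cite{So}, and the hyperspherical separation of the
zero range model, as in \cite{Ef,WC}. Section 4 estimates the terms with
at most five collisions by inverting time. This is the conformal
symmetry of resonant interactions (\cite{WC}); a similar inversion is
used in \cite{Ca}. Section 5 estimates the remainder by reducing it, in
the spirit of \cite{Y16}, to a singular integral in the radial
variable. Section 6 proves statement (2).

\section{Preliminaries}

\subsection{Integral kernels of the two-body resolvents}

For $a\ne b$ there is an angle $\gamma\in(0,\pi/2)$ such that
$|z_b|=|z|\cos\gamma$ and $|z^b|=|z|\sin\gamma$ for $z\in X_a$. In
particular $X$ is the direct sum of $X_a$ and $X_b$. Let $B$ be a ball
in $X^a$ containing the support of $V_a$, and let $\Omega_a=B+X_a$.
Points of $\Omega_a$ are written $(y,z)$. Functions on $\Omega_a$ are
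regarded as $L^2(B)$-valued functions of $z$, and $\xi$ is dual to $z$.

The outgoing fundamental solution of $-\Delta-\lam^2$ in $\R^n$,
$n=4,6$, satisfies
\begin{equation}\label{green}
G_n(\lam,r)=e^{i\lam r}r^{2-n}g_n(\lam r),\qquad
(t\pa_t)^jg_n(t)=O(\la t\ra^{(n-3)/2}).
\end{equation}
Also $(\lam\pa_\lam)^jG_n=O(\lam r^{3-n})$ for $j\ge1$ and
$\lam r\le1$.

Since $H^a\ge0$, the resonance $\ph_a$, if it exists, has one sign and
behaves like $1/|x^a|$. Thus zero is not an eigenvalue. The cut-off
resolvent of $H^a$ is meromorphic in $k=\sqrt E$, and its only possible
pole in $\Im k\ge0$ is a simple one at $k=0$. The resonance expansion
of waves (\cite[Ch.~3]{DZ}) therefore gives
\begin{equation}\label{decay}
C_a(s)=V_a\cos(s\sqrt{H^a})V_a,\qquad \|C_a(s)\|\les e^{-cs},\quad s\ge0.
\end{equation}
The two-body $T$-matrix is
\[
\tm_a(k)=V_a-V_a(H^a-k^2)^{-1}V_a=\frac{m_a(k)}{ik},\qquad
m_a(k)=ikV_a+\int_0^\infty e^{iks}C_a(s)\,ds .
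\]
If $a$ is resonant and $\int V_a\ph_a=\sqrt{4\pi}$, then
$m_a(0)=V_a\ph_a\otimes V_a\ph_a$; otherwise $m_a(0)=0$ (\cite{JK}).

At total energy $\lam^2$ we put $k=(\lam^2-|\xi|^2)^{1/2}$,
$\Im k\ge0$, and regard $\tm_a$ as a Fourier multiplier in $z$. Let
$R_0=(H_0-\lam^2)^{-1}$ and
$O_a(\lam)=(H_0+V_a-\lam^2)^{-1}V_a=R_0\tm_a$. With $r=|x^a-y|$,
\begin{equation}\label{fibre}
\widehat{O_au}(x^a,\xi)=\int_B\frac{e^{ikr}}{4\pi ikr}
\big(m_a(k)\hat u(\cdot,\xi)\big)(y)\,dy .
\end{equation}
Since $ie^{ikr}/2k$ is the partial Fourier transform of $G_4$,
\begin{multline}\label{kernel}
O_au(x)=\int G_6(\lam,|x-y-z|)V_a(y)u(y,z)\,dydz\\
-\int_0^\infty\!\!\int\frac{G_4(\lam,D_s)}{2\pi r}
\big(C_a(s)u(\cdot,z)\big)(y)\,dydzds,
\end{multline}
where $D_s=((r+s)^2+|x_a-z|^2)^{1/2}$. For $\lam>0$ we take boundary
values from $\Im\lam>0$, and $O_a(-\lam)$ has the conjugate kernel. The
far field of $O_au$ is a constant times
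$\lam^{1/2}e^{i\lam|x|}|x|^{-5/2}\Eg_au(x/|x|)$, where
\begin{equation}\label{far}
\Eg_a(\lam)u(\theta)=\frac1{|\theta^a|}\int_Be^{-i\lam\theta^a\cdot y}
\big(m_a(\lam|\theta^a|)\hat u(\cdot,\lam\theta_a)\big)(y)\,dy,
\qquad\theta\in\Sp^5 .
\end{equation}

\subsection{Faddeev's equations}

On $L^2(\Omega)=\bigoplus_aL^2(\Omega_a)$ let
$\tm=\operatorname{diag}(\tm_a)$. Let $K_{ab}=1_{\Omega_a}R_01_{\Omega_b}$
for $a\ne b$, $K_{aa}=0$, and
\[
A(\lam)=K\tm,\qquad (Au)_a=\sum_{b\ne a}O_bu_b\big|_{\Omega_a},\qquad
A^T=\tm K .
\]
We write $Ou=\sum O_au_a$ and $\Eg u=\sum\Eg_au_a$. Suppose
$(1+A)u=F$, and put $\psi_a=-O_au_a$ and $\psi=\sum\psi_a$. Then
$u_a+\psi_a=F_a+\psi$ on $\Omega_a$. Hence
\begin{equation}\label{fad}
\tm_au_a=V_a(\psi+F_a),\qquad\psi_a=-R_0\tm_au_a,\qquad
(H-\lam^2)\psi=-\sum V_aF_a .
\end{equation}
In particular $F=0$ and $\psi=0$ imply $u=0$.

Let $\hat f\in C_0^\infty(X)$ vanish near the three planes
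$\{\xi^a=0\}$. Such $f$ are dense in $L^p$ for $1<p<\infty$. The
restrictions of $f_\lam=\delta(H_0-\lam^2)f$ to the $\Omega_a$ decrease
rapidly in $z$. By \eqref{fad} and Lemma \ref{fixed} below, the usual
stationary formula becomes
\begin{equation}\label{stat}
Wf=f-2\int_0^\infty O(\lam)(1+A(\lam))^{-1}f_\lam\,\lam\,d\lam .
\end{equation}

\subsection{Some results from harmonic analysis}

\begin{lemma}\label{ha}
\begin{enumerate}
\item[{\rm(1)}] If the mixed Hessian of a real phase $\Psi(z,z')$ has
rank at least two on the support of $a\in C_0^\infty$, then the
operator with kernel $e^{i\tau\Psi}a$ has $L^2$ norm $O(\tau^{-1})$.
\item[{\rm(2)}] The Hilbert transform is bounded in
$L^p(\R,|c|^\beta dc)$ for $-1<\beta<p-1$.
\item[{\rm(3)}] Let $2\le p<\infty$. If $S(\lam)$ and $\lam S'(\lam)$
are uniformly bounded from $L^2(\Sp^5)$ to $L^p(\Sp^5)$, then $S$ is a
Fourier multiplier from $L^p(\R;L^2(\Sp^5))$ to $L^p(\R\times\Sp^5)$.
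\end{enumerate}
\end{lemma}
For (1) and (2) see \cite[Ch.~IX and V]{St}. The bound in (1) is
uniform on compact families of phases. By a Fourier expansion of $a$,
it also holds for operator valued amplitudes. Statement (3) is a case
of the theorem of Weis \cite{We}: by Khinchin's inequality, bounded
sets of operators from $L^2$ to $L^p$ are $R$-bounded when $p\ge2$.

\section{Reduction by the low energy analysis}

\subsection{Weighted estimates of $A(\lam)$}

For $0<\lam\le\lam_1$ let $\Hg^{\beta,\alpha}$ be the space with norm
\[
\|u\|_{\beta,\alpha}
=\|(\lam\la z\ra)^\beta\la\lam z\ra^{\alpha-\beta}u\|_{L^2(\Omega)} .
\]
For dyadic $T\ge1$, $1_T$ is the indicator of $T\le\la z\ra<2T$. Fix a
large $C_1$, and a smooth $\zeta$ which is $0$ for $|z|\le C_1$ and $1$
for $|z|\ge2C_1$. We use the derivation
\[
\Dg=\lam\pa_\lam-\zeta(\lam z)\,z\cdot\nabla_z,\qquad\ad A=[\Dg,A].
\]
An {\it exterior derivative} is an operator
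$\lam^{-1}\tilde\zeta(\lam z)\pa_{z_i}$, where $\tilde\zeta$ is a symbol
of order zero supported in $|z|\ge C_1$. Finally $P=\chi_0(D_z)$, where
$\chi_0\in C_0^\infty$ equals $1$ for $|\xi|\le2\lam_1$.

\begin{lemma}\label{blocks}
With $\tau=\lam T$ and $\tau'=\lam T'$,
\begin{align}
\|1_TA1_{T'}\|+\|1_TPA1_{T'}\|&\les
\frac{\tau^{1/2}\tau'^{3/2}}{(\tau+\tau')^2}\,
\frac{\la\tau+\tau'\ra^{1/2}}{\la\tau\wedge\tau'\ra},\label{blockA}\\
\|1_TK1_{T'}\|&\les\lam\,\frac{(\tau\tau')^{3/2}}{(\tau+\tau')^4}\,
\frac{\la\tau+\tau'\ra^{3/2}}{\la\tau\wedge\tau'\ra}.\label{blockK}
\end{align}
These bounds persist if we apply $\ad$ repeatedly and compose with
exterior derivatives on either side. For $\ad^jA$, $j\ge1$, the bound
\eqref{blockA} holds with the extra factor $1\wedge(\tau+\tau')$. Each
$1_TA1_{T'}$ is compact.
\end{lemma}
\begin{proof}
Put $D=\la z\ra+\la z'\ra$. For bounded $D$ the kernels in
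\eqref{kernel} are locally integrable and give compact operators.

For large $D$, the distance between $(y,z)\in\Omega_a$ and
$(y',z')\in\Omega_b$ is comparable to $D$. Moreover $D_s\gtrsim D$ and
$D_s=|z-z'|+O(\la s\ra)$, and $r\sim|z|$ when $|z|$ is large. For
bounded $z$, $1/r$ is a Hilbert--Schmidt kernel on $B\times B$. By
\eqref{green}, \eqref{decay} and \eqref{kernel}, the kernel of $A$ is
therefore $e^{i\lam|z-z'|}$ times an amplitude, with values in the
Hilbert--Schmidt operators on $L^2(B)$, of size
\[
\la z\ra^{-1}D^{-2}\la\lam D\ra^{1/2}.
\]
This bound is stable under $\lam\pa_\lam$, under
$\la z'\ra\nabla_{z'}$, and, for large $|z|$, under $\la z\ra\nabla_z$.
Convolution in $z$ with a Schwartz function preserves this form, which
covers $PA$. For $K$ the amplitude has size $D^{-4}\la\lam D\ra^{3/2}$.

Schur's test gives both bounds without the factor
$\la\tau\wedge\tau'\ra^{-1}$. The mixed Hessian of $|z-z'|$ on
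$X_a\times X_b$ is $|z-z'|^{-1}$ times the sum of an invertible matrix
and a matrix of rank one. Rescale both shells to unit size and apply
Lemma \ref{ha} (1) with parameter $\tau\wedge\tau'$. This gives the
missing factor.

The field $\lam\pa_\lam-z\cdot\nabla_z-z'\cdot\nabla_{z'}$ annihilates
the phase. Removing its $z$-part where $\lam|z|\les1$, or its $z'$-part
where $\lam|z'|\les1$, produces only bounded symbols. So does an
exterior derivative. If $\tau+\tau'$ is small, then
$\ad=\lam\pa_\lam$, and the remark after \eqref{green} gives the extra
factor.
\end{proof}

From now on $0<\ep<1/16$. Schur's test over $T,T'$ gives the following
bounds, uniformly in $\lam$. They are stable under $\ad$ and exterior
derivatives.
\begin{align}
A,\ PA&:\Hg^{\beta,\alpha}\to\Hg^{\beta,\alpha'},\quad
-\tfrac12<\beta<\tfrac32,\ \ \alpha>0,\ \
\alpha'<1\wedge(\alpha+\tfrac12),\label{mapA}\\
\ad^jA&:\Hg^{1/2+\ep,1/2}\to\Hg^{1/2-\ep,5/8},\quad j\ge1,\label{mapD}\\
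\lam^{-1}K&:\Hg^{-1/2-\ep,-1/8}\to\Hg^{1/2-\ep,1/4}.\label{mapK}
\end{align}
We also record that
\begin{gather}
\|\Eg(\lam)u\|_{L^q(\Sp^5)}\les\lam^{-3/2}\|u\|_{1/2+\ep,5/6},
\qquad q<3,\label{mapE}\\
|\la\bar F,\tm u\ra|\les
\lam^{-1}\|u\|_{1/2+\ep,9/16}\|F\|_{1/2-\ep,9/16}.\label{mapt}
\end{gather}
To see this, rescale $z$ so that $\lam=1$. The part of $u$ in
$|z|\le1$ is integrable. The Fourier transform of the rest lies in
$H^\alpha(\R^3)$, where $\alpha$ is the second index.

For \eqref{mapE}, functions in $H^{5/6}$ have uniformly bounded $L^3$
traces on spheres, and $|\theta^a|^{-q}$ is integrable on $\Sp^5$.

For \eqref{mapt}, use $\|\tm(k)\|\les1+|k|^{-1}$. The first term is
handled by Schwarz's inequality. For the second, use $L^2$ traces on
spheres where $|\xi|\le2$, and Hardy's inequality
$\||\xi|^{-\beta}\hat u\|\les\||z|^\beta u\|$, $\beta=\frac12\pm\ep$,
where $|\xi|\ge2$.

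\subsection{Low energy behavior of $(1+A(\lam))^{-1}$}

\begin{lemma}\label{fixed}
Let $1/2<\alpha<1$. For $\lam>0$, $1+A(\lam)$ is invertible in
$\la z\ra^{-\alpha}L^2(\Omega)$, and the inverse is norm continuous in
$\lam$, also from $\Im\lam>0$. If $(1+A(\lam))u=F$, then
\begin{equation}\label{optical}
\lam^2\|\Eg(\lam)u\|_{L^2(\Sp^5)}^2\les|\la\bar F,\tm u\ra|.
\end{equation}
\end{lemma}
\begin{proof}
The bound \eqref{blockA} holds also for $\Im\lam\ge0$ near the positive
axis, because $e^{-\Im\lam|z-z'|}$ is a symbol. Multiplied by
$(T/T')^\alpha$, it is summable in $T,T'$. Hence $A(\lam)$ is compact
and norm continuous. If $\lam^2\notin\R$, then $1+A(\lam)$ is injective
by \eqref{fad}, and so invertible.

Let $F$ have compact support, let $\lam_n^2=\lam^2+i/n$, and put
$u_n=(1+A(\lam_n))^{-1}F$. Suppose $\|u_n\|\to\infty$ along a
subsequence. By compactness we may assume $u_n/\|u_n\|\to u\ne0$, with
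$(1+A(\lam))u=0$. By \eqref{fad} and (i) of Section 1, the
corresponding $\psi_n$ are locally bounded in $L^2$. So the $\psi$ of
$u$ vanishes and $u=0$, a contradiction. Thus $u_n$ is bounded and $F$
is in the range of $1+A(\lam)$. A Fredholm operator of index zero with
dense range is invertible.

For $\lam^2\notin\R$ put $g=\sum_a\tm_au_a\in L^2(X)$. By \eqref{fad},
$\sum_a\la\overline{\psi+F_a},\tm_au_a\ra$ is real and $\psi=-R_0g$.
Hence $\Im\la\bar g,R_0g\ra\le|\la\bar F,\tm u\ra|$. Now let $\lam$
become real. The right side converges by \eqref{mapt}, in which $9/16$
may be replaced by any $\alpha>1/2$ when $\lam$ is fixed. On the left,
restrict the Fourier integral to directions in a compact set on which
no $\theta^a$ vanishes. There the traces of $\hat g$ on spheres
converge in $L^2$, and $\hat g(\lam\theta)=(i\lam)^{-1}\Eg u(\theta)$
in the limit. Exhausting the sphere gives \eqref{optical}.
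\end{proof}

The next lemma is a uniqueness theorem for the zero range model. No
boundary condition is imposed at the point of triple collision. Let
$\mathcal R$ be the set of resonant pairs.

\begin{lemma}\label{rellich}
Let the scalar functions $u_a$ on $X_a$ be integrable on $|z|\le1$ and
belong to $\la z\ra^{-9/16}L^2$ on $|z|\ge1$. Suppose that, with
$\lam=1$,
\begin{equation}\label{contact}
u_a(z)=\sum_{b\in\mathcal R,\ b\ne a}\frac2{|z^b|}
\int_{X_b}G_4(\lam,|z-z'|)u_b(z')\,dz',
\end{equation}
and that $\sum_{b\in\mathcal R}\hat u_b(\theta_b)/|\theta^b|=0$ on
$\Sp^5$. Then $u=0$.
\end{lemma}
\begin{proof}
By \eqref{contact}, $u_a$ is smooth for $z\ne0$. Let $F_b(r,x_b)$ be
the single layer potential of $u_b$ in $\R^4$, with kernel
$G_4(1,\cdot)$. It satisfies $\pa_rF_b(+0,\cdot)=-u_b/2$. Put
$\psi=\sum_{b\in\mathcal R}2F_b(|x^b|,x_b)/|x^b|$. In the mean square
sense (\cite{AH}), $F_b$ is asymptotic to a fixed constant times
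$e^{i|x|}|x|^{-3/2}\hat u_b(x_b/|x|)$. So the last hypothesis gives
\begin{equation}\label{small}
R^{-1}\int_{R<|x|<2R}|\psi|^2dx\to0\qquad(R\to\infty).
\end{equation}

Choose $\Phi>0$, homogeneous of degree zero and smooth off the resonant
planes, which equals $|x|/|x^b|$ near $X_b\setminus\{0\}$ for
$b\in\mathcal R$. Then $U=-|x|^2\Delta\Phi/\Phi$ is bounded, and
$v=\psi/\Phi$ is locally Lipschitz on $X\setminus\{0\}$. By
\eqref{contact}, the derivative of $|x^b|\psi$ in $|x^b|$ at $X_b$ is
$-u_b+u_b=0$. Hence Green's formula has no boundary terms at the
planes, and
\[
\int\big(\nabla v\cdot\nabla w+U|x|^{-2}vw-vw\big)\Phi^2dx=0
\]
for Lipschitz $w$ with compact support in $X\setminus\{0\}$.

Let $\Lambda$ be the selfadjoint operator in $L^2(\Sp^5,\Phi^2d\theta)$
defined by the closure of the form
$\int(|\nabla w|^2+U|w|^2)\Phi^2d\theta$. Let $Q$ be its spectral
projection for a bounded interval. Then
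$Y(\rho)=\rho^{5/2}Qv(\rho\,\cdot)$ solves
$Y''+Y=\rho^{-2}(\Lambda Q+\frac{15}4)Y$. By Gronwall's inequality,
$\|Y\|^2+\|Y'\|^2$ is bounded below for $\rho\ge1$ unless $Y=0$. But
\eqref{small} and the equation show that its means over suitable long
intervals tend to zero. Thus $Y=0$ for every $Q$, and $\psi=0$. The
singular part of $\psi$ at $X_b$ gives $F_b(0,\cdot)=0$, that is,
$k^{-1}\hat u_b=0$. So $u_b=0$ for $b\in\mathcal R$, and $u=0$ by
\eqref{contact}.
\end{proof}

\begin{proposition}\label{uniform}
If zero is regular, then uniformly for $0<\lam\le\lam_1$,
\[
\|(1+A(\lam))^{-1}F\|_{1/2+\ep,1/2}\les\|F\|_{1/2-\ep,5/8}.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{fixed} we need only consider small $\lam$.

We first choose an exponent. For $\lam=0$, write \eqref{contact} for
$|z|^{2+\varsigma}u$ in the variable $\log|z|$. It becomes a
convolution equation whose kernel is Hilbert--Schmidt on $L^2(\Sp^2)^3$
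and decays exponentially if $|\varsigma|<1$. Its symbol is the
restriction to a vertical line of a compact operator valued function,
analytic in $|\Re\varsigma|<1$, which tends to zero as
$|\Im\varsigma|\to\infty$. By the analytic Fredholm theorem, there is
$\ep_1\in(0,\ep)$ such that one minus the symbol is invertible on
$\Re\varsigma=\ep_1$. Taking Fourier transforms, we obtain:
\begin{quote}
$(*)$ For $\lam=0$, \eqref{contact} has no nontrivial solution with
$\|u\|_{L^2(|z|\sim T)}\les T^{-1/2-\ep_1}$ for all $T>0$.
\end{quote}

Put $\omega(\tau)=\tau^{1/2+\ep_1}$ for $\tau\le1$ and
$\omega(\tau)=\tau^{5/8}$ for $\tau\ge1$, and let
$\tri u\tri=\sup_T\omega(\lam T)\|1_Tu\|$. Since
$\|u\|_{1/2+\ep,9/16}\les\tri u\tri$, it suffices to prove
$\tri u\tri\les\|(1+A)u\|_{1/2-\ep,5/8}$. If this fails, there are
$\lam_n\to0$ and $u_n$ with $\tri u_n\tri=1$ such that
$F_n=(1+A(\lam_n))u_n\to0$ in $\Hg^{1/2-\ep,5/8}$.

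Choose $T_n$ with $\omega(\lam_nT_n)\|1_{T_n}u_n\|\ge1/2$. By
\eqref{blockA}, the blocks weighted by $\omega(\tau)/\omega(\tau')$
decay geometrically off the diagonal, and also along it as
$\tau\to\infty$. Hence $\lam_nT_n$ is bounded. Rescale $z$ by $T_n$ and
normalize. In each case below the rescaled blocks converge in norm to
compact operators. By the off-diagonal decay, a subsequence of the
$u_n$ then converges locally in $L^2$ to a solution $u\ne0$ of the
limiting homogeneous equation.

(a) Suppose $T_n$ is bounded. Then $(1+A(0))u=0$ and
$\|1_Tu\|\les T^{-1/2-\ep_1}$. By \eqref{kernel}, $O(0)1_T$ has norm
$\les T^{3/2}R^2(R+T)^{-2}$ into $L^2(|x|\sim R)$. So $\psi=-O(0)u$ has
norm $\les R^{1-\ep_1}$ there. By \eqref{fad} and regularity, $\psi=0$.
Hence $u=0$.

In the other two cases $T_n\to\infty$. The first term of \eqref{kernel}
disappears in the limit. In the second, $y$ and $s$ drop out of $r$ and
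$D_s$, and $\int C_b(s)ds=m_b(0)$. So $u$ is independent of $y$ and
solves \eqref{contact}.

(b) Suppose $\lam_nT_n\to0$. Then $u$ contradicts $(*)$.

(c) Suppose $\lam_nT_n$ has a positive limit. We may rescale by
$1/\lam_n$ instead, and $u$ solves \eqref{contact} with $\lam=1$. By
\eqref{optical} and \eqref{mapt},
$\lam_n^{3/2}\|\Eg(\lam_n)u_n\|_2\to0$. By \eqref{far} the weak limit
of $\lam_n^{3/2}\Eg(\lam_n)u_n$ is a nonzero multiple of
$\sum_{b\in\mathcal R}\hat u_b(\theta_b)/|\theta^b|$. Lemma
\ref{rellich} gives $u=0$.

Each case is a contradiction.
\end{proof}

\begin{lemma}\label{generic}
Fix two of the potentials, resonant or not, and let the third be
$\kappa U$ with $0\le U\in C_0^\infty$, $U\ne0$. Then zero is regular
for all but countably many $\kappa>0$.
\end{lemma}
\begin{proof}
Let $H\psi=0$ and $\la x\ra^{\ep-1}\psi\in L^2$. For real cut-offs
$\phi$ we have $\la\phi\bar\psi,H\phi\psi\ra=\|\psi\nabla\phi\|^2$. Use
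this on conic pieces of $|x|\sim R$ which meet at most one $\Omega_a$.
Since $H^a\ge0$, the $L^2(|x|\sim R)$ norm is $O(R^{-\ep})$ for
$U^{1/2}\psi$, for $\nabla_{x_a}\psi$ near $X_a$, and for $\nabla\psi$
away from the planes. Now apply Green's formula with a cut-off at scale
$R$ which depends only on $x_a$ near each $X_a$. It shows that
$\int U\psi\bar\psi'=0$ for solutions belonging to different $\kappa$.
By unique continuation $U^{1/2}\psi\ne0$ if $\psi\neq0$, and $L^2(X)$
is separable.
\end{proof}

\subsection{Decomposition of the wave operator}

In the rest of this section and in Sections 4 and 5, zero is regular.

\begin{proposition}\label{M}
We have $(1+A)^{-1}=\sum_{j=0}^4(-PA)^j+M(\lam)\tm$, where, for every
$1/2<\alpha<1$,
\[
\|M(\lam)\|_{\Hg^{-1/2-\ep,-\alpha}\to\Hg^{1/2+\ep,\alpha}}\les\lam .
\]
This bound is stable under $\ad$ and exterior derivatives on either
side.
\end{proposition}
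\begin{proof}
With $K_1=(1-P)K$, the identity holds for
\[
M=-A(1+A)^{-1}AK(A^T)^2
+\sum_{j=1}^4(-1)^j\sum_{i=0}^{j-1}(PA)^iK_1(A^T)^{j-1-i}.
\]
Read the first term from the right. By \eqref{mapA}, its transpose,
\eqref{mapK} and Proposition \ref{uniform}, the second index takes the
values
\[
-\alpha,\quad-\tfrac12,\quad-\tfrac18,\quad\tfrac14,\quad\tfrac58,
\quad\tfrac12,\quad\alpha .
\]
The first index changes from $-\frac12-\ep$ to $\frac12-\ep$ at $K$,
and to $\frac12+\ep$ at the inverse.

Conjugation by the flow of $\Dg$ turns $\ad$ into an ordinary
derivative. So $\ad^j(1+A)^{-1}$ is a sum of products in which
$(1+A)^{-1}$ alternates with factors $\ad^iA$, $i\ge1$. By \eqref{mapD}
it obeys the bound of Proposition \ref{uniform}. Exterior derivatives
fall on the outer factors.

On the support of $1-\chi_0$, $k$ is imaginary and $|k|\ge\lam_1$.
Hence $K_1$ is bounded in $L^2$, and for large $\la z\ra+\la z'\ra$ its
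kernel decreases rapidly, as do its $\lam\pa_\lam$ and exterior
derivatives. So $K_1$ has norm $O(\lam^{1+2\ep})$ between the stated
spaces, and \eqref{mapA} handles the other factors.
\end{proof}

Let $W^b$ be the wave operator $W_-$ of $H_0+V_b$. By \cite{Y95,Y16} it
is bounded in $L^p(X)$ for $1<p<3$. We have
\[
\tm_bf_\lam=V_b\,\delta(H_0+V_b-\lam^2)W^bf
=\frac1{2\pi i}\big(O_b(\lam)-O_b(-\lam)\big)^TW^bf .
\]
This identity holds in $L^2_{loc}(d\lam;\la z\ra^\alpha L^2)$, a space
on which the right side depends continuously on $W^bf\in L^2$. Thus
\eqref{stat} gives
\[
W\chi(H_0)=\chi(H_0)-2\sum_{j=0}^4(-1)^jZ_j
-\frac1{\pi i}\sum_{a,b}(Z_{ab}^+-Z_{ab}^-)W^b,
\]
where
\begin{align*}
Z_jf&=\int_0^\infty O(\lam)(PA(\lam))^jf_\lam\,\chi(\lam^2)\lam\,d\lam,\\
Z^\pm_{ab}&=\int_0^\infty O_a(\lam)M_{ab}(\lam)O_b(\pm\lam)^T
\chi(\lam^2)\lam\,d\lam .
\end{align*}
It remains to bound $Z_j$ and $Z^\pm_{ab}$ in $L^p$ for $3/2<p<3$.

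\section{Proof of Theorem \ref{main} (1): estimate of $Z_j$}

We begin with an estimate at fixed energy. For $\xi\in X_a$ and
$\eta\in X_b$, $a\ne b$, let $Q(\xi,\eta)=|w|^2$, where $w\in X$ is the
point with $w_a=\xi$ and $w_b=\eta$. After isometric identifications,
\[
Q(\xi,\eta)=|\xi|^2+(\sin\gamma)^{-2}|\eta-\xi\cos\gamma|^2,
\]
which is symmetric in $\xi$ and $\eta$.

\begin{lemma}\label{Q}
For $3/2<p<3$, the operators with kernels
\[
\big|E-|\xi|^2\big|^{-1/(2p')}\,(Q(\xi,\eta)-E\pm i0)^{-1}\,
\big|E-|\eta|^2\big|^{-1/(2p)}
\]
are bounded in $L^p(\R^3)$, uniformly in $E\ne0$.
\end{lemma}
\begin{proof}
By scaling, $E=\pm1$. The kernel
$|\xi|^{-1/p'}|\eta|^{-1/p}(|\xi|^2+|\eta|^2)^{-1}$ is homogeneous of
degree $-3$. Schur's test with a power of $|\eta|$ shows that it is
bounded in $L^p$ for $4/3<p<4$. This settles $E=-1$. For $E=1$, the two
weights lie in $L^p_{loc}$ and $L^{p'}_{loc}$ respectively, because
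$p,p'<3$. So it also settles the region away from the compact set
$\{Q=1\}$.

On that set $|\xi|$ and $|\eta|$ cannot both equal $1$. Using a
partition of unity by products, and transposition, we may assume that
both variables are bounded and that $\eta$ stays away from the unit
sphere. The first weight is radial and lies in $L^p_{loc}$. So it
suffices to bound, uniformly in $\varrho$, the $L^p$ norm of the
unweighted output on the sphere $|\xi|=\varrho$.

There the operator is the restriction to a sphere of the Fourier
multiplier $ce^{\mp ik|x|}/|x|$, where $k^2=(1-\varrho^2)\sin^2\gamma$
and the exponential is bounded. The piece $|x|\les1$ has a bounded
kernel. The piece $|x|\sim T\ge1$ has norm $O(T^{-1})$ in $L^2$. For
real $k\ge0$ its kernel is
$O(T^2\la T\xi\ra^{-1}\la T(|\xi|-k)\ra^{-N})$, and for imaginary $k$
the same holds with $k=0$. So it has norm $O(1)$ in $L^1$ and
$L^\infty$, and norm $O(T^{-2/\max(p,p')})$ in $L^p$. By Bernstein's
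inequality, restriction to a sphere costs $T^{1/p}$. The sum over
dyadic $T$ converges because $p>3/2$.
\end{proof}

\paragraph{Reduction to point sources.}
We have $m_a(k)=ikV_a-ikV_a(H^a-k^2)^{-1}V_a$. The last term has a
kernel in $L^2(B\times B)$ which depends analytically on $k$. In $Z_j$
the energy is bounded, and so is each momentum $\xi$, owing to the
factors $P$ and $f_\lam$. We may thus insert a smooth cut-off in $k^2$.
Then $Z_j$ is an absolutely convergent superposition of operators in
which each $\tm_a$ is replaced by $k^{-1}n(k)\,\delta_y\otimes\delta_{y'}$.
Here $n$ is scalar, and is smooth with bounded support on each of the
half-lines $[0,\infty)$ and $i[0,\infty)$.

For $a\ne b$ the planes $y+X_a$ and $y'+X_b$ intersect. So $R_0$
between them is $R_0$ between $X_a$ and $X_b$, composed with
translations along these planes. We may therefore take $y=y'=0$, at the
cost of inserting translations in $z$, and in $x$ at the two ends.

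Take the Fourier transform from $\lam^2$ to time $t$. Let $\gamma_a$
denote restriction to $X_a$. Apart from $P$, $\chi(H_0)$ and
translations, we must estimate compositions
\begin{equation}\label{chain}
I_{a_0}^*1_{t<0}\;k^{-1}n_0(k)\;\mathcal K_{a_0a_1}\;k^{-1}n_1(k)\cdots
\mathcal K_{a_{j-1}a_j}\;k^{-1}n_j(k)\;I_{a_j},
\end{equation}
where
\[
I_af(t)=\gamma_ae^{-itH_0}f,\qquad
\mathcal K_{ab}g(t)=\int_{t'<t}\gamma_ae^{-i(t-t')H_0}\gamma_b^*g(t')\,dt'.
\]

\paragraph{Inversion of time.}
Represent a function $u(t,z)$ on $\R\times X_a$ by
$U(t)=e^{-it\Delta_z}u(t)$. Then $k^2$ becomes $i\pa_t$. With
$\sigma=1/(4t)$, define $U^\sharp$ and $U^\flat$ by
\[
|t|^{3/2}U(t,z)=\int e^{ic\sigma}U^\sharp(c,z)\,dc,\qquad
|t|^{1/2}U(t,z)=\int e^{ic\sigma}U^\flat(c,z)\,dc,
\]
and put
\[
\|u\|_{\Xg_p}^p=\int|U^\sharp|^p|c|^{(1-p)/2}dcdz,\qquad
\|u\|_{\Yg_p}^p=\int|U^\flat|^p|c|^{1/2}dcdz .
\]
The dual of $\Xg_p$ under $\int dtdz$ is $\Yg_{p'}$. Translations in
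$z$ and $P$ are bounded in both spaces. By Lemma \ref{ha} (2), so are
the multiplications by $1_{\pm t>0}$ when $3/2<p<3$.

Since $|t-t'|=4|tt'||\sigma-\sigma'|$, the form with kernel
$|t-t'|^{-1/2}$ is invariant under the inversion. Hence
$\Xg_2=\dot H^{-1/4}(\R_t;L^2)$ and $\Yg_2=\dot H^{1/4}(\R_t;L^2)$, in
terms of $U$. All factors of \eqref{chain} act boundedly between these
spaces and $L^2(X)$. For $\mathcal K_{ab}$ this is Lemma \ref{Q} with
$p=2$, since its kernel in energy and momentum is a multiple of
$(Q-E-i0)^{-1}$. So the following computations need only be made for
test functions supported away from $t=0$.

\begin{lemma}
For $3/2<p<3$, the following operators are bounded:
\[
I_a:L^p\to\Xg_p,\qquad I_a^*:\Yg_p\to L^p,\qquad
\mathcal K_{ab}:\Yg_p\to\Xg_p,\qquad k^{-1}n(k):\Xg_p\to\Yg_p .
\]
The last norm is controlled by finitely many derivatives of $n$.
\end{lemma}
\begin{proof}
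For $u=I_af$ we have
$U(t,z)=(4\pi it)^{-3/2}\int e^{i\sigma|x^a|^2}f(x^a,z)\,dx^a$. Up to a
constant factor on each half-line $\pm t>0$, $U^\sharp$ is $\sqrt c$
times the mean of $f(\cdot,z)$ over the sphere $|x^a|^2=c$, for $c>0$.
H\"older's inequality bounds $I_a$, and duality bounds $I_a^*$.

The same formula shows that $\mathcal K_{ab}$, as a map from
$|t'|^{1/2}U(t',z')$ to $|t|^{3/2}U(t,z)$, has the kernel
\[
\epsilon(\sigma,\sigma')\,
e^{i\sigma(Q(z,z')-|z|^2)-i\sigma'(Q(z,z')-|z'|^2)}
\]
with respect to $d\sigma'dz'$. Here $\epsilon$ depends only on the
signs of $\sigma$, $\sigma'$ and $\sigma-\sigma'$. The first two signs
give bounded multipliers. With $\epsilon=1_{\pm(\sigma-\sigma')>0}$,
the operator preserves $E=c+|z|^2=c'+|z'|^2$, and for fixed $E$ its
kernel is a multiple of $(Q-E\pm i0)^{-1}$. Now apply Lemma \ref{Q}.

The operator $k^{-1}$ is convolution in $t$ with a multiple of
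$t_+^{-1/2}$. From $|t'|^{3/2}U$ to $|t|^{1/2}U$ it has the kernel
$\epsilon(\sigma,\sigma')|\sigma-\sigma'|^{-1/2}$, with $\epsilon$ of
the same kind. It is thus a combination of cut-offs $1_{\pm t>0}$ and
multipliers $1_{\pm c>0}|c|^{-1/2}$, and maps $\Xg_p$ to $\Yg_p$.

Next, $I_a\,n(|D_{x^a}|)I_a^*$ is a constant times the multiplier
$1_{k^2>0}\,k\,n(k)$. By Mikhlin's theorem in $\R^3$ it maps $\Yg_p$ to
$\Xg_p$. The reflection $U(t)\mapsto U(-t)$ is an isometry of both
spaces and changes the sign of $k^2$. So the same holds for
$1_{k^2<0}\,k\,n(k)$. Finally $k^{-1}n=k^{-1}(kn)k^{-1}$.
\end{proof}

Hence \eqref{chain} is bounded in $L^p$, and so is $Z_j$.

\section{Proof of Theorem \ref{main} (1): estimate of $Z^\pm_{ab}$}

Transposition and conjugation preserve the form of $Z=Z^\pm_{ab}$ and
the bounds on $M$. By duality and interpolation we may assume $2<p<3$.
Put $\delta=1/2-1/p\in(0,1/6)$. Choose $\ep$ and $\alpha$ so that
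\[
p<\frac6{2+\ep},\qquad
\max\Big(\frac56,\ \frac34+\frac{3\delta}2\Big)<\alpha<1 .
\]

Decompose $Z$ smoothly into pieces with $\lam\sim\mu$, $\mu$ dyadic. In
\eqref{stat} only finitely many $\mu$ occur, and our bounds will be
uniform in their number. Let $\Pi\in C_0^\infty(|z|<1/2)$ equal $1$
near $0$, and put $\Pi_L=\Pi(\lam z/L)$. Write $M=\sum_LM_L$ over
dyadic $L\ge1$, where $M_1=\Pi_1M\Pi_1$ and
$M_L=\Pi_LM\Pi_L-\Pi_{L/2}M\Pi_{L/2}$.

Now rescale $x$, $z$ and $\lam$ by $\mu$, and divide $M$ by $\mu$. The
piece with indices $\mu,L$ becomes
\[
Z_{\mu,L}=\int\eta(\lam)O_a(\lam)M_L(\lam)O_b(\pm\lam)^Td\lam,
\]
with $\eta$ in a bounded subset of $C_0^\infty((1/2,2))$. In
\eqref{fibre} we now have $r=|x^a-\mu y|$, and $m_a(\mu k)$ in place of
$m_a(k)$. All constants below are independent of $\mu\les1$.

Let $\hh$ be the space with norm $\|(1\wedge|z|)^{1/2+\ep}u\|_2$. The
kernel of $M_L$ is supported in $|z|,|z'|\le L$, and one of
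$|z|,|z'|$ is comparable to $L$ if $L>1$. Also $\lam\pa_\lam-\Dg$ is an
exterior derivative multiplied by $O(L)$. So Proposition \ref{M} gives
\begin{equation}\label{ML}
\|\pa_\lam^jM_L\|_{\hh^*\to\hh}\les L^{j-\alpha}.
\end{equation}
If $u\in\hh$ is supported in $|z|\le L$, then
\begin{equation}\label{hh}
\begin{gathered}
\|u\|_{L^1}\les L^{3/2}\|u\|_\hh,\qquad
\|\hat u\|_{L^2(|\xi|\le\nu)}\les\nu^{1/2+\ep}\|u\|_\hh\quad(\nu\ge1),\\
\|\hat u\|_{L^2(|\xi|=\varrho)}\les L^{1/2}\|u\|_\hh\quad(\varrho\les1).
\end{gathered}
\end{equation}

\subsection{Estimates of $O_a(\lam)$}

Split $O_a=O^{lo}+O^{hi}$ by a smooth cut-off, with $|\xi|\le8$ in
$O^{lo}$ and $|\xi|\ge4$ in $O^{hi}$. By \eqref{kernel}, $O^{lo}$ is a
superposition over $y$ and $s$ of scalar kernels, acting on $(C_a(s)u)(y)$
or on $V_a(y)u(y)$. Up to powers of $\la s\ra$, their $j$-th
derivatives in $\lam$ are bounded by
\begin{equation}\label{lo}
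r^{-1}\la x-z\ra^{j-3/2}.
\end{equation}
The kernel of $O^{hi}$ and its $\lam$-derivatives are
$O(r^{-1}|x-z|^{-N})$ for large $|x-z|$. Moreover
\begin{equation}\label{hi}
\|\pa_\lam^jO^{hi}u\|_{L^q(X)}\les\|u\|_\hh,\qquad2\le q<6/(2+\ep).
\end{equation}
Indeed, for $|\xi|\sim\nu\ge4$ the fibre \eqref{fibre} maps $L^2(B)$ to
$L^q(X^a)$ with norm $\les\nu^{-3/q}$. For the term $i\mu kV_a$ of
$m_a(\mu k)$, use Young's inequality in $y$ when $\mu\nu\ge1$.
Bernstein's inequality in $x_a$ costs $\nu^{3/2-3/q}$. By \eqref{hh}
the total is $\nu^{2+\ep-6/q}$, which is summable over dyadic $\nu$.

\begin{lemma}\label{crude}
Let $\|u\|_\hh\le1$, with $u$ supported in $|z|\le L$, and let
$1\le q<6/(2+\ep)$. Then, for a large $C_2$, a fixed $C$ and
$\rho\ge C_2L$,
\begin{gather*}
\|\pa_\lam^jO_au\|_{L^q(|x|\le C_2L)}\les L^{C+j},\\
\|\pa_\lam^j\big(e^{-i\lam\rho}\rho^{5/2}O_au(\rho\,\cdot)\big)\|_{L^q(\Sp^5)}
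\les L^{C+j},\\
\|\pa_\lam^j\big(e^{-i\lam\rho}\rho^{5/2}O_au(\rho\,\cdot)
-c\lam^{1/2}\Eg_au\big)\|_{L^2(\Sp^5)}\les L^{C+j}\rho^{-1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{lo} and \eqref{hi}. The others
follow from \eqref{kernel}, \eqref{decay} and the asymptotics of $G_n$.
For $x=\rho\theta$ we use
\[
D_s=\rho-\theta_a\cdot z-\mu\theta^a\cdot y+\mu s|\theta^a|
+O\big((L+s)^2/\rho\big),
\]
together with $\|\rho/r\|_{L^q(\Sp^5)}\les1$ and
$\|\rho/r-|\theta^a|^{-1}\|_{L^2(\Sp^5)}\les\rho^{-1/2}$.
\end{proof}

The next lemma contains the sharp powers.

\begin{lemma}\label{shell}
Let $\ell\ge2$, $S\ge\ell$ and
$\Sigma=\{x:||x|-S|\les\ell\}$. Suppose that
$u(\lam)=\int e^{-i\lam s}\check u(s)\,ds$, where $\check u$ is
supported in $||s|-S|\les\ell$, $|z|\le\ell$, and that
$\|u\|_{L^2(\R;\hh)}\le1$. Then $v=\int\eta(\lam)O_a(\lam)u(\lam)\,d\lam$
satisfies
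\begin{align}
\|v\|_{L^p(\Sigma)}&\les S^{-5\delta}\ell^{1/2+2\delta}\log\ell,
\label{plus}\\
\|v\|_{L^{p'}(\Sigma)}&\les S^{5\delta}\ell^{1/4-\delta/2}.\label{minus}
\end{align}
\end{lemma}
\begin{proof}
The part $O^{hi}$ contributes $O(S^{-N})$ if $S\gg\ell$. If
$S\sim\ell$, it contributes $O(1)$ and $O(\ell^{6\delta})$
respectively, by \eqref{hi} and H\"older's inequality. This is
sufficient because $\delta<1/6$.

For $O^{lo}$ write $v=\int_Br^{-1}U(r,x_a,y)\,dy$. Absorbing the
cut-off in $\xi$ and constants into $\hat u$,
\[
\hat U(r,\xi)=\int\eta(\lam)e^{ikr}m_a(\mu k)\hat u(\lam,\xi)\frac{d\lam}k
=\int_\Gamma\eta(\lam)e^{ikr}m_a(\mu k)\hat u(\lam,\xi)\frac{dk}\lam .
\]
The contour $\Gamma$ runs down the imaginary axis to $0$ and then along
the positive axis. We use Minkowski's inequality in $y$, and the fact
that $b\mapsto\int_\Gamma e^{ikr}b(k)\,dk$ is bounded from
$L^2(\Gamma)$ to $L^2(0,\infty)$.

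\smallskip\noindent{\it Proof of \eqref{plus}.} Let
$\Phi(s,r,\xi)=\int_\Gamma e^{ikr-i\lam s}\eta(\lam)m_a(\mu k)\lam^{-1}dk$.
Then $\|\Phi w\|_{L^2(dr)}\les\|w\|$ for $w\in L^2(B)$. Also
$\|\Phi\|\les\la s\ra^{-1/2}$ for $r\le|s|/2$. For $|\xi|\ge1/4$ this
follows from van der Corput's lemma, since $|d^2\lam/dk^2|\gtrsim1$ on
both parts of $\Gamma$. For $|\xi|\le1/4$ the phase is not stationary.
As $0<p-2<1$, it follows that
\[
\int_0^\infty\|\Phi w\|^2r^{2-p}dr\les\la s\ra^{2-p}\|w\|^2 .
\]
Minkowski's inequality in $s$ and Plancherel's theorem in $\xi$ give
\[
\|r^{1-p/2}U\|_{L^2(drdx_ady)}\les\ell^{1/2}S^{1-p/2}.
\]
By \eqref{lo} and Schwarz's inequality, the supremum of $|U|$ over
$\Sigma$ has $L^2(dy)$ norm $\les(\ell/S)^{3/2}(\log\ell)^{1/2}$.
Finally
\[
\int|U|^pr^{2-p}drdx_a\le\sup|U|^{p-2}\int|U|^2r^{2-p}drdx_a ,
\]
and \eqref{plus} follows.

\smallskip\noindent{\it Proof of \eqref{minus}.} Write $U=\sum U_\kappa$
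by smooth cut-offs to $|k|\sim\kappa$, with $\kappa$ dyadic and
$\ell^{-1/2}\le\kappa\les1$. The lowest piece covers all of
$|k|\les\ell^{-1/2}$. Since $|dk|\sim d\lam/|k|$, we have
$\|U_\kappa\|_2\les\kappa^{-1/2}$. For the lowest piece this uses the
last bound in \eqref{hh}:
\[
\int_{|k|\les\kappa}\|\hat u\|^2|k|^{-1}d\xi d\lam\les\ell\kappa
\sim\kappa^{-1}.
\]
Integrate by parts along $\Gamma$; there is no boundary term at the
corner. The derivative $\pa_k$ costs $\kappa S$ on $\hat u$, and
$1/\kappa\le\kappa S$ on the other factors. Hence
\[
\|(1+r/(\kappa S))U_\kappa\|_2\les\kappa^{-1/2}.
\]
The norm of $(1+r/(\kappa S))^{-1}$ in $L^{1/\delta}(\Sigma)$ is
$\les(\kappa^3S^5\ell)^\delta$. By H\"older's inequality the left side
of \eqref{minus} is
$\les S^{5\delta}\ell^\delta\sum_\kappa\kappa^{3\delta-1/2}$, which
gives the claim.
\end{proof}

\subsection{Estimate of a single piece}

\begin{lemma}\label{piece}
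There is $c>0$, locally uniform in $p$, such that
$\|Z_{\mu,L}\|_{L^p\to L^p}\les L^{-c}$.
\end{lemma}
\begin{proof}
Let $\ell=2L^{1+\vartheta}$ with $\vartheta>0$ small, and let
$\Sigma_n=\{(n-1)\ell\le|x|<n\ell\}$, $n\ge1$. By Lemma \ref{crude} and
\eqref{ML}, once the factors $e^{i\lam|x|}$ are removed, each
derivative in $\lam$ costs $L$. So integration by parts gives
\[
\|1_{\Sigma_n}Z_{\mu,L}1_{\Sigma_{n'}}\|\les L^{-N}|n-n'|^{-N}
\]
for every $N$ when $|n-n'|$ exceeds a constant.

Let $|n-n'|\les1$, $S=n\ell$, and let $f$ be supported in
$\Sigma_{n'}$ with $\|f\|_p=1$. Put
$w(\lam)=\tilde\eta(\lam)1_{|z|\le L}O_b(\pm\lam)^Tf$, where
$\tilde\eta\in C_0^\infty((1/2,2))$ equals $1$ on the support of
$\eta$. By the same integration by parts, the part of $\check w$
outside a window $||s|-S|\les\ell$ has norm $O(L^{-N}S^{5\delta})$ in
$L^2(\R;\hh^*)$. By the dual of \eqref{minus}, the part inside has norm
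$\les S^{5\delta}\ell^{1/4-\delta/2}$.

By \eqref{ML}, multiplication by $\tilde\eta M_L$ has norm
$\les L^{-\alpha}$, and enlarges the window by $\ell$ up to a relative
error $O(L^{-N})$. Apply \eqref{plus} to the main part and Lemma
\ref{crude} to the errors. We get
\[
\|1_{\Sigma_n}Z_{\mu,L}1_{\Sigma_{n'}}\|
\les L^{-\alpha}\ell^{3/4+3\delta/2}\log\ell+L^{-N}\les L^{-c}
\]
if $\vartheta$ is small. Now sum in $\ell^p$ over $n$.
\end{proof}

\subsection{Summation over the energy}

At low energy the problem is almost scale invariant, so the pieces do
not decay as $\mu\to0$. We subtract their far field. For the sign $+$,
put $F_{\mu,L}=0$. For the sign $-$, define $F_{\mu,L}$ in polar
coordinates by the operator valued kernel
\[
(\rho\rho')^{-5/2}\int e^{i\lam(\rho-\rho')}\eta(\lam)S_L(\lam)\,d\lam,
\qquad S_L=|c|^2\lam\,\Eg_aM_L\overline{\Eg_b}^{\,T},
\]
restricted to the union over $n\ge0$ of the sets
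$2^n\le\rho<2^{n+1}$, $2^{n-1}\le\rho'<2^{n+2}$.

Applied to $\Eg_au$, the derivative $\lam\pa_\lam$ gives $\Eg_a\Dg u$
plus terms of the same form as $\Eg_au$. This is because
$\lam\pa_\lam-z\cdot\nabla_z$ annihilates $e^{-i\lam\theta_a\cdot z}$.
By \eqref{mapE} and Proposition \ref{M}, therefore,
\begin{equation}\label{SL}
\|\pa_\lam^jS_L\|_{L^2(\Sp^5)\to L^p(\Sp^5)}\les L^{5/6-\alpha}.
\end{equation}
So $\|F_{\mu,L}\|_{L^p\to L^p}\les L^{5/6-\alpha}$ by Schur's test in
$\rho$.

Undo the scaling and sum $F_{\mu,L}$ over $\mu$. On each pair of
comparable dyadic annuli, the weights in $\rho$ and $\rho'$ are
comparable to constants which cancel. There the sum is a Fourier
multiplier in $\rho$, and by \eqref{SL} it satisfies Lemma \ref{ha} (3)
with constant $O(L^{5/6-\alpha})$. Since
$L^p(\Sp^5)\subset L^2(\Sp^5)$, the operator $\sum_{\mu,L}F_{\mu,L}$ is
bounded in $L^p(X)$.

It remains to sum the differences. Let
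$\varpi(x)=(|x|\wedge|x|^{-1})^\beta$ with $\beta>0$ small. We claim
that, in the rescaled variables,
\begin{equation}\label{error}
\|\varpi^{-1}(Z_{\mu,L}-F_{\mu,L})\varpi^{-1}\|_{L^2\to L^2}\les L^C .
\end{equation}
If $\rho,\rho'\ge C_2L$, Lemma \ref{crude} and integration by parts
bound the radial kernel of the difference, as an operator in
$L^2(\Sp^5)$, by
\[
L^C(\rho\rho')^{-5/2}(\rho\wedge\rho')^{-1/2}\la\rho-\rho'\ra^{-N}.
\]
In the ball of radius $C_2L$, use the first bound of Lemma \ref{crude}
with $q>2$. H\"older's inequality then absorbs $|x|^{-\beta}$, and
integration by parts gives rapid decay in the other variable. This
proves \eqref{error}.

Interpolate \eqref{error} with the unweighted bound $O(L^{-c})$ in
$L^{p_1}$, where $p_1>p$ is very close to $p$. For some $\vartheta>0$
and $c'>0$ we obtain
\[
\|\varpi^{-\vartheta}(Z_{\mu,L}-F_{\mu,L})\varpi^{-\vartheta}\|_{L^p\to L^p}
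\les L^{-c'} .
\]
In the original variables the weight is $\varpi(\mu x)$, and
$\sum_\mu\varpi(\mu x)^\vartheta\les1$. By H\"older's inequality,
\[
\sum_{\mu,L}|\la(Z_{\mu,L}-F_{\mu,L})f,g\ra|
\les\sum_\mu\|\varpi(\mu\,\cdot)^\vartheta f\|_p
\|\varpi(\mu\,\cdot)^\vartheta g\|_{p'}\les\|f\|_p\|g\|_{p'} .
\]
This completes the proof of statement (1). \qed

\section{Proof of Theorem \ref{main} (2)}

Here we use Lemmas \ref{blocks} and \ref{fixed} at fixed $\lam>0$ only,
so regularity is not needed. Suppose that $W\chi(H_0)$ is bounded in
$L^p$ for some $p\notin(3/2,3)$. By interpolation we may take $p=3/2$
or $p=3$. Let $\chi(\lam^2)\ne0$ on an interval $J\subset(0,\infty)$.

\paragraph{Step 1. The scattering matrix is bounded in $L^3(\Sp^5)$.}
Let $S=W_+^*W_-$, and let $g$ be a Schwartz function. As
$t\to+\infty$,
\[
W\chi(H_0)e^{-itH_0}g-e^{-itH_0}S\chi(H_0)g\to0\quad\mbox{in }L^2 .
\]
The function $(2t)^3|e^{-itH_0}g(2t\xi)|$ tends to a fixed multiple of
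$|\hat g(\xi)|$. This holds in $L^2$ for all $g\in L^2$, and in $L^p$
for Schwartz $g$. Fatou's lemma gives
$\|\widehat{S\chi(H_0)g}\|_p\les\|\hat g\|_p$. Take for $\hat g$
products of a radial and an angular function. It follows that the
scattering matrix $S(\lam)$ is bounded in $L^p(\Sp^5)$ for almost every
$\lam\in J$.

Let $\phi$ be smooth on $\Sp^5$ and vanish near the three sets
$\{\theta^b=0\}$, and put $\phi_\lam(x)=\int e^{i\lam\theta\cdot x}\phi(\theta)\,d\theta$.
By \eqref{fad}, the standard formula for the scattering matrix reads
\[
S(\lam)\phi=\phi+c(\lam)\Eg(\lam)u,\qquad u=(1+A(\lam))^{-1}\phi_\lam,
\qquad c(\lam)\ne0 .
\]
Since $\tm(1+K\tm)^{-1}$ is symmetric,
$S(\theta,\theta')=S(-\theta',-\theta)$. So in either case $S(\lam)$ is
bounded in $L^3$. Fix such a $\lam$.

\paragraph{Step 2. No wave is scattered into the resonance.}
We have $\hat u_b\in H^\alpha$ for all $\alpha<1$. So near
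$\{\theta^a=0\}$ the terms $\Eg_bu_b$, $b\ne a$, lie in $L^3$. By
\eqref{far} and the continuity of traces, as $|\theta^a|\to0$ the
function $|\theta^a|\Eg_au_a$ converges in $L^2$ of the angles to
\[
\sqrt{4\pi}\,\la V_a\ph_a,\hat u_a(\cdot,\lam\omega)\ra,\qquad
\omega\in\Sp^2\subset X_a .
\]
Since $|\theta^a|^{-1}\notin L^3$, this limit vanishes. Thus
$\la g_0,u\ra=0$ whenever $g_0$ is a smooth average over $\omega$ of
$V_a\ph_a(y)e^{-i\lam\omega\cdot z}$, placed in the component $a$. Such
$g_0$ belong to $\la z\ra^\alpha L^2$ for $\alpha>1/2$, and
$\la g_0,\phi_\lam\ra=0$. Therefore
\begin{equation}\label{orth}
\la(1+A^T)^{-1}A^Tg_0,\phi_\lam\ra=0\quad\mbox{for all }\phi .
\end{equation}

\paragraph{Step 3. The second collision contradicts this.}
Since $(-\Delta)^{-1}V_a\ph_a=-\ph_a$, $A^Tg_0$ is the corresponding
average of $-\tm w$. Here $w_a=0$, and for $b\ne a$, $w_b$ is the
restriction to $\Omega_b$ of $\ph_a(x^a)e^{-i\lam\omega\cdot x_a}$.

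Now $\hat\ph_a(\eta)=-|\eta|^{-2}\widehat{V_a\ph_a}(\eta)$. So
$\hat w_b(y,\xi)$ is smooth and rapidly decreasing away from the point
$\xi=-\lam\omega_b$, and near that point
\[
\hat w_b=c\,e^{-i\lam\omega\cdot y}|\xi+\lam\omega_b|^{-2}
+O(|\xi+\lam\omega_b|^{-1}),\qquad c\ne0 .
\]
As $|\omega_b|=\cos\gamma<1$, this point is not on the sphere $k=0$.
Hence $\tm w\in\la z\ra^\alpha L^2$ for every $\alpha>1/2$, with
continuous dependence on $\omega$. So \eqref{orth} holds for each single
$\omega$.

Put $g=(1+A^T)^{-1}\tm w$. By the transpose of \eqref{mapA},
$g-\tm w=-A^Tg\in\la z\ra^{1/4}L^2$. Equation \eqref{orth} says that
\[
\sum_c\int_Be^{i\lam\theta^c\cdot y}\hat g_c(y,-\lam\theta_c)\,dy=0
\]
as a distribution on the part of $\Sp^5$ where no $\theta^c$ vanishes.
There each map $\theta\mapsto\theta_c$ is a submersion. So $g-\tm w$
contributes an element of $H^{-1/4}_{loc}$.

Take $b\ne a$ with $V_b\ne0$, and a point $\theta$ of the two-sphere
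$\{\theta_b=\omega_b\}$. Except for finitely many such points, no
$\theta^c$ vanishes, and the contribution of $\tm w$ from the third
pair is smooth near $\theta$. The contribution of the pair $b$ is,
modulo $L^2_{loc}$, a nonzero constant times
\[
\la e^{i\lam\theta^b\cdot y},\,\tm_b(\lam\sin\gamma)\,
e^{-i\lam\omega^b\cdot y}\ra\ |\theta_b-\omega_b|^{-2}.
\]
The function $|\xi|^{-2}$ is not in $H^{-1/4}_{loc}(\R^3)$. So the
coefficient vanishes whenever $|\theta^b|=|\omega^b|=\sin\gamma$.

This coefficient is the two-body scattering amplitude of $V_b$ at
momentum $k=\lam\sin\gamma$. It vanishes in all directions for almost
every $\lam\in J$, and hence for all $k>0$ by analyticity. As
$k\to\infty$ with fixed momentum transfer, the amplitude converges to
$\hat V_b$. Thus $V_b=0$, a contradiction. This proves statement (2).
\qed

\begin{thebibliography}{99}
\small
\bibitem{AH} S. Agmon and L. H\"ormander, {\it Asymptotic properties of
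solutions of differential equations with simple characteristics},
J. Analyse Math. {\bf 30} (1976), 1--38.
\bibitem{BS} M. Beceanu and W. Schlag, {\it Structure formulas for wave
operators}, Amer. J. Math. {\bf 142} (2020), 751--807.
\bibitem{Ca} A. Carbery, {\it Restriction implies Bochner--Riesz for
paraboloids}, Math. Proc. Cambridge Philos. Soc. {\bf 111} (1992),
525--529.
\bibitem{CMY} H. Cheng, C. Miao and X. Yao, {\it Endpoint mapping
properties of wave operators for Schr\"odinger operators in dimensions
$n\ge3$}, arXiv:2610.00869.
\bibitem{DMSY} G. Dell'Antonio, A. Michelangeli, R. Scandone and
K. Yajima, {\it $L^p$-boundedness of wave operators for the
three-dimensional multi-centre point interaction}, Ann. Henri
Poincar\'e {\bf 19} (2018), 283--322.
\bibitem{DZ} S. Dyatlov and M. Zworski, {\it Mathematical theory of
scattering resonances}, Amer. Math. Soc. (2019).
\bibitem{Ef} V. Efimov, {\it Energy levels arising from resonant
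two-body forces in a three-body system}, Phys. Lett. B {\bf 33} (1970),
563--564.
\bibitem{Fa} L. D. Faddeev, {\it Mathematical aspects of the three-body
problem in the quantum scattering theory}, Israel Program for
Scientific Translations (1965).
\bibitem{FH} R. Froese and I. Herbst, {\it Exponential bounds and
absence of positive eigenvalues for $N$-body Schr\"odinger operators},
Comm. Math. Phys. {\bf 87} (1982), 429--447.
\bibitem{GG} M. Goldberg and W. R. Green, {\it The $L^p$ boundedness of
wave operators for Schr\"odinger operators with threshold
singularities}, Adv. Math. {\bf 303} (2016), 360--389.
\bibitem{Ha} A. Hassell, {\it Distorted plane waves for the 3 body
Schr\"odinger operator}, Geom. Funct. Anal. {\bf 10} (2000), 1--50.
\bibitem{Ho} Y. Hong, {\it Strichartz estimates for $N$-body
Schr\"odinger operators with small potential interactions}, Discrete
Contin. Dyn. Syst. {\bf 37} (2017), 5355--5365.
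\bibitem{IO} R. J. Iorio and M. O'Carroll, {\it Asymptotic completeness
for multi-particle Schroedinger Hamiltonians with weak potentials},
Comm. Math. Phys. {\bf 27} (1972), 137--145.
\bibitem{JK} A. Jensen and T. Kato, {\it Spectral properties of
Schr\"odinger operators and time-decay of the wave functions}, Duke
Math. J. {\bf 46} (1979), 583--611.
\bibitem{JN} A. Jensen and S. Nakamura, {\it $L^p$-mapping properties
of functions of Schr\"odinger operators and their applications to
scattering theory}, J. Math. Soc. Japan {\bf 47} (1995), 253--273.
\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, {\it Spectral
analysis of $N$-body Schr\"odinger operators}, Ann. of Math. {\bf 114}
(1981), 519--567.
\bibitem{SS} I. M. Sigal and A. Soffer, {\it The $N$-particle
scattering problem: asymptotic completeness for short-range systems},
Ann. of Math. {\bf 126} (1987), 35--108.
\bibitem{So} A. V. Sobolev, {\it The Efimov effect. Discrete spectrum
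asymptotics}, Comm. Math. Phys. {\bf 156} (1993), 101--126.
\bibitem{St} E. M. Stein, {\it Harmonic analysis}, Princeton Univ.
Press (1993).
\bibitem{Va} A. Vasy, {\it Structure of the resolvent for three-body
potentials}, Duke Math. J. {\bf 90} (1997), 379--434.
\bibitem{We} L. Weis, {\it Operator-valued Fourier multiplier theorems
and maximal $L_p$-regularity}, Math. Ann. {\bf 319} (2001), 735--758.
\bibitem{WC} F. Werner and Y. Castin, {\it Unitary gas in an isotropic
harmonic trap: symmetry properties and applications}, Phys. Rev. A
{\bf 74} (2006), 053604.
\bibitem{Yaf} D. R. Yafaev, {\it On the theory of the discrete spectrum
of the three-particle Schr\"odinger operator}, Mat. Sb. {\bf 94}
(1974), 567--593.
\bibitem{Y95} K. Yajima, {\it The $W^{k,p}$-continuity of wave
operators for Schr\"odinger operators}, J. Math. Soc. Japan {\bf 47}
(1995), 551--581.
\bibitem{Y16} K. Yajima, {\it Remarks on $L^p$-boundedness of wave
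operators for Schr\"odinger operators with threshold singularities},
Doc. Math. {\bf 21} (2016), 391--443.
\end{thebibliography}
\end{document}
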